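\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,upgreek}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\tO}{\tilde{\mathcal O}}
\newcommand{\tL}{\tilde L}
\newcommand{\eps}{\epsilon}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Normalizing constants of log-concave densities:\\
sharp costs without strong convexity,\\ and the effect of a Lipschitz Hessian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the number of first-order queries needed to compute $Z=\int_{\R^d}e^{-U}$
with relative error $\eps$, for a convex $U$ with $L$-Lipschitz gradient which
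exceeds its minimum by $d$ at distance $R$ from the minimizer. Up to logarithmic
factors, and in high dimension, this number is $\min\{\sqrt{dL}\,R,d^2\}/\eps^2$.
If the Hessian is $\tL$-Lipschitz and $\theta=\tL R^3/d\le1$, it is
$d+d\theta^2/\eps^2$. If $\theta\ge1$ and $U$ is $(2d/R^2)$-strongly convex, then
$d\theta^{1/3}/\eps^2$ queries suffice, and our upper and lower bounds differ by
at most $d^{1/6}$. These results give the optimal exponents of $d$ and $\eps$ in
all four cases of a theorem of Brosse, Durmus and Moulines.

\medskip\noindent\textbf{Keywords:} normalizing constants, query complexity,
dimensional reduction, multilevel Monte Carlo.
\end{abstract}

\section{Introduction}

Consider a differentiable convex potential $U:\R^d\to\R$ with
$Z=\int e^{-U(x)}dx<\infty$, and the density $\pi=e^{-U}/Z$. We ask how many
evaluations of $U$ and $\nabla U$ are needed to approximate $Z$.

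Free energies and Bayes factors are both computed from such integrals. Brosse,
Durmus and Moulines \cite[Theorem 1]{BDM} obtained polynomial costs in four cases,
according to whether $U$ is strongly convex and whether its Hessian is Lipschitz.
Later work on smooth potentials has concentrated on the strongly convex case with
no condition on the Hessian. We treat all four cases, with emphasis on the other
three.

The rest of this section describes the estimator and states the results. Upper
bounds are derived in Section~\ref{sec:upper} and lower bounds in
Section~\ref{sec:lower}. Section~\ref{sec:PS}, which can be read separately,
expresses $\log Z$ as the expected value of a convex program. The remaining proofs
are in Section~\ref{sec:proofs}.

\subsection*{Notations and conventions}

We write $|\cdot|$ for Euclidean and Frobenius norms and $\|\cdot\|$ for operator
norms. In matrix inequalities a scalar stands for a multiple of the identity. The
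letters $c,C$ denote positive universal constants, which may change from line to
line. As in \cite{BDM}, we assume $U(0)=0=\min U$. A function $V$ is
\emph{$B$-admissible} if it is convex, $V(0)=0=\min V$, and $\nabla V$ is
$B$-Lipschitz. A query at $x$ returns $(U(x),\nabla U(x))$, and arithmetic is
exact. The \emph{cost} of an algorithm is its maximal number of queries. The
symbols $\tO$ and $\tilde\Omega$ hide universal constants and powers of
$\log(d\kappa/\eps)$, with $\kappa$ as in \eqref{eq:param}.

\subsection*{Presentation of the algorithm}

After a linear change of variables and a negligible modification of $U$, the task
is to compute $\E e^{-V(G)}$, where $V$ is admissible and $G$ is standard Gaussian.

Let $\ell$ be a power of two and $\T=\R^2/\ell\mathbb Z^2$. Let $e(z)\in\R^P$, with
$P=(2\ell^2+1)^2$, list the real orthonormal Fourier basis functions of $L^2(\T)$
with frequencies $\mathbf k/\ell$, where $\mathbf k\in\mathbb Z^2$ and
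$|\mathbf k|_\infty\le\ell^2$. Let $\Sigma$ be diagonal with entries
$\exp\{-\uppi|\mathbf k|^2/(2\ell^2)\}$. Set $f=\Sigma e$ and $D=dP$. A matrix
$\psi\in\R^{d\times P}$ defines a field $z\mapsto\psi f(z)$ with values in $\R^d$.
For a power of two $n$, let $\T_n$ be the regular grid with $n^2$ points. Define
\[
J(\psi)=\frac{|\psi-\xi|^2}2+\int_\T V(\psi f(z))\,dz,\qquad
J_n(\psi)=\frac{|\psi-\xi|^2}2+\frac{\ell^2}{n^2}\sum_{z\in\T_n}V(\psi f(z)).
\]
Denote the minima by $F(\xi),F_n(\xi)$ and the minimizers by
$\psi_\infty(\xi),\psi_n(\xi)$. A superscript indicates the potential when needed.

For standard Gaussian $\xi$ and polylogarithmic $\ell$, we show that
$\ell^{-2}\E F(\xi)$ is close to $-\log\E e^{-V(G)}$. The algorithm draws one $\xi$
and approximates $F(\xi)$ on a fine grid. It then estimates $\E F-F(\xi)$ from
approximate minimizers of many other programs, most of them on coarse grids.

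The assumptions are those of \cite{BDM}.
\begin{description}
\item[H1.] $\nabla U$ is $L$-Lipschitz.
\item[H2($m$).] $U-m|\cdot|^2/2$ is convex.
\item[H3.] $U$ is of class $C^3$ and $\|\nabla^2U(x)-\nabla^2U(y)\|\le\tL|x-y|$.
\end{description}
Besides these constants, the algorithm knows a radius $R$ such that
\begin{equation}\label{eq:R}
U(x)\ge d\quad\text{whenever }|x|\ge R.
\end{equation}
By convexity, $U(x)\ge d|x|/R$ for such $x$. If $m>0$, one can take
$R=\sqrt{2d/m}$. Under the growth condition of \cite{BDM},
\begin{equation}\label{eq:growth}
U(x)\ge\rho_1|x|-\rho_2,
\end{equation}
one can take $R=(d+\rho_2)/\rho_1$. The scale-free parameters are
\begin{equation}\label{eq:param}
\kappa=LR^2/d\ge2,\qquad\theta=\tL R^3/d.
\end{equation}

\begin{theorem}\label{thm:upper}
Assume \textbf{H1}, \textbf{H2}$(0)$ and \eqref{eq:R}, and let
$\eps,\mu\in(0,1/2]$. There is an estimator with $\PP(|\hat Z/Z-1|>\eps)\le\mu$
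whose cost is at most $\log(1/\mu)$ times the following.
\begin{center}\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|l|l|}\hline
further assumptions & cost\\\hline
none & $\tO\big(d\eps^{-2}\min\{\kappa^{1/2},d\}\big)$\\\hline
\textbf{H3} &
$\tO\big(d+d\eps^{-2}\min\{\kappa^{1/2},d,\theta^2,\theta^{1/2}\}\big)$\\\hline
\textbf{H3} and \textbf{H2}$(2d/R^2)$ &
$\tO\big(d+d\eps^{-2}\min\{\kappa^{1/2},d,\theta^2,\theta^{1/3}\}\big)$\\\hline
\end{tabular}
\end{center}
Values of $U$ are used only for the term $\theta^{1/3}$. The other bounds are
attained with gradients alone.
\end{theorem}

\begin{theorem}\label{thm:lower}
Let $d\ge C$, $e^{-cd}\le\eps\le c$ and $\tL\in[0,\infty]$. Consider the potentials
satisfying \textbf{H1}, \textbf{H2}$(0)$, \textbf{H3} and one of the following:
\begin{enumerate}
\item[(a)] \textbf{H2}$(m)$, where $L\ge2m>0$ and $R=\sqrt{2d/m}$;
\item[(b)] condition \eqref{eq:growth}, where $R=(d+\rho_2)/\rho_1$,
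$L\ge C\rho_1^2/\rho_2$, $\tL\ge C\rho_1^3/\rho_2^2$, $\kappa\ge C$ and
$\theta\ge C\sqrt d$.
\end{enumerate}
On either class, every estimator with $\PP(|\hat Z/Z-1|>\eps)\le1/4$ has cost
\[
\tilde\Omega\big(d+d\eps^{-2}\min\{\kappa^{1/2},\,d,\,\theta^2,\,
1+\theta^{1/3}d^{-1/6}\}\big).
\]
\end{theorem}

Class (a) satisfies \eqref{eq:R}, so the lower bound applies to each line of
Theorem~\ref{thm:upper}. The two theorems agree up to logarithms when \textbf{H3}
is dropped ($\tL=\infty$). Under \textbf{H3} they agree when $\theta\le1$, when
$\kappa$ is bounded, and when $\tL\ge L^{3/2}$. For the remaining values of $\tL$
we do not determine the optimal cost. The gap there is at most $d^{1/6}$ for the
third line and $d^{1/2}$ for the second.

If $L,\tL,m,\rho_1,\rho_2$ are fixed positive numbers obeying the conditions of
Theorem~\ref{thm:lower}, there is no gap. Omitting logarithms, the costs are:
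\begin{center}\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|c|}\hline
 & $m>0$ & $m>0$, \textbf{H3} & $m=0$ & $m=0$, \textbf{H3}\\\hline
\cite{BDM} & $d^3\eps^{-4}$ & $d^{5/2}\eps^{-3}$ & $d^7\eps^{-4}$ & $d^{13/2}\eps^{-3}$\\\hline
optimal & $d\eps^{-2}$ & $d\eps^{-2}$ & $d^{3/2}\eps^{-2}$ & $d^{3/2}\eps^{-2}$\\\hline
\end{tabular}
\end{center}
The logarithmic factors are large, and we make no claim about practical performance.

The closest earlier result is that of Ge, Lee and Lu \cite{GLL}. For $m>0$ they
proved the upper bound $\tO((d^{4/3}\kappa+d^{7/6}\kappa^{7/6})\eps^{-2})$ and the
lower bound $d^{1-o(1)}\eps^{-2+o(1)}$. Their annealing scheme uses
$\tO(d\eps^{-2})$ samples, so it benefits from newer samplers. A sample costs
$\tO(\kappa^{2/3}d^{1/3})$ queries in \cite{CCRZ}, and $\tO(\kappa^{1/2}d^{1/4})$
from a warm start in \cite{CCLZ}. For $L/m\le2$ and constant accuracy it costs
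$d^{o(1)}$ \cite{OAI}. No sampler takes this scheme below $d\eps^{-2}$, whereas
Theorem~\ref{thm:upper} goes below it when $\theta$ and $\eps$ are small. For a
posterior with $N$ observations, $m\asymp N$ and $\tL=O(N)$, our cost is
$\tO(d+d^2/(N\eps^2))$. Without strong convexity one can also use the methods
developed for volumes \cite{CV,KV,LPST}. These need only function values, and their
cost is at least cubic in $d$.

The representation of $\log Z$ is a form of the dimensional reduction of Parisi
and Sourlas \cite{PS}; rigorous versions appear in \cite{KLP,BI,ADG}. We need one
with few modes and a quantitative error, and we prove it directly. A different
formula for $\log Z$ as an expected optimum is used in \cite{HJ}. The estimator of
$\E F$ combines the Maurey--Pisier interpolation \cite{Pis} with multilevel Monte
Carlo \cite{Gil}, which was applied to normalizing constants in \cite{GLL} and to
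minimizers in \cite{Asi}.

\section{Theoretical analysis of the algorithm}\label{sec:upper}

It suffices to estimate $\log Z$ within $C\eps$ with probability $3/4$. One then
rescales $\eps$ and takes the median of $O(\log(1/\mu))$ runs. The first result is
proved in Section~\ref{sec:PS}, and the next four in Section~\ref{sec:tools}.

\begin{theorem}\label{thm:PS}
If $V$ is $B$-admissible, $B\ge2$ and $\ell\ge C\log^{3/2}(dB/\eps)$, then
\[
\big|\ell^{-2}\E F(\xi)+\log\E e^{-V(G)}\big|\le\eps.
\]
\end{theorem}

We use the smallest such $\ell$. In every application $\ell$ and $P$ are $\tO(1)$,
and $D=\tO(d)$. The functions $F$ and $F_n$ are Moreau envelopes of convex functions
minimized at $0$. Hence $\nabla F(\xi)=\xi-\psi_\infty(\xi)$, and both
$|\psi_\infty|$ and $|\psi_n|$ are at most $|\xi|$.

\begin{proposition}\label{prop:grid}
If $V$ is $B$-admissible and $n\ge8\ell^2$, then
\[
|F_n-F|\le C\ell^6(1\wedge B)\frac{|\xi|^2}{n^2},\qquad
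|\psi_n-\psi_\infty|^2\le C\ell^6(1\wedge B)^2\frac{|\xi|^2}{n^2}.
\]
\end{proposition}

\begin{proposition}\label{prop:ml}
Let $g_0=0$ and let $g_1,\dots,g_M$ be randomized procedures, $g_j$ having cost at
most $4^jw$. Suppose that $\E|g_j(\xi)-\nabla F(\xi)|^2\le4^{-j}v$ for
$0\le j\le M$, where the expectation includes the Gaussian $\xi$. Given $\xi$, one
can compute at cost $2M4^Mw$ a statistic $\hat\Delta$ with
\[
\E\{F(\xi)+\hat\Delta-\E F\}^2\le C(M+1)4^{-M}v.
\]
\end{proposition}

We take $g_j=\xi-\hat\psi_n$, where $n=2^{j+2}\ell^2$ and $\hat\psi_n$ approximates
$\psi_n$. Root mean squared error $\eps$ then costs $\tO(w(1+v\eps^{-2}))$.

To compute $\hat\psi_n$ we use accelerated variance reduction \cite{AZ}, in a form
close to \cite{ZSC}. We include a proof because some of our gradients are inexact.

\begin{lemma}\label{lem:vr}
On a Euclidean space, let $q$ be known and $1$-strongly convex, and let
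$h_1,\dots,h_k$ be convex with $\mathcal L$-Lipschitz gradients. From a point of
suboptimality at most $\Delta_0$, one can minimize $q+k^{-1}\sum_ih_i$ to expected
accuracy $\delta$ with $O((k+\sqrt{k\mathcal L})\log(2+\Delta_0/\delta))$
evaluations of the $\nabla h_i$. Each evaluation may have an error of norm at most
$\sqrt\delta/5$.
\end{lemma}

The last tool serves only to avoid function values.

\begin{lemma}\label{lem:values}
Let $W$ be $L$-admissible, let $X$ be a field with $\sup|X|\le r$, and let $\bar w$
be the mean of $W\circ X$ on $\T_n$. Gradients of $W$ suffice to compute
\begin{enumerate}
\item[(i)] an estimate of $\bar w$ with mean squared error $\eps^2$, at cost
$O(n^2+(\ell^4Lr^2/\eps)^{2/3}\log^2(2n))$;
\item[(ii)] for $\eta\in(0,1/2]$, a number in $[(1-\eta)\bar w-\eps,\bar w]$, at cost
$O(n^2\eta^{-1}\log(2+Lr^2/\eps))$.
\end{enumerate}
\end{lemma}

\subsection{Convex potential}\label{sec:convex}

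We prove the first line of Theorem~\ref{thm:upper}. Convexity and integration by
parts give $\pi(U)\le\pi(\ip x{\nabla U})=d$, so $\pi(|x|)\le2R$. Set
$\sigma=4R/\eps$ and $V=U(\sigma\,\cdot)$. Since $1-e^{-u^2/2}\le u$,
\[
(1-\eps/2)Z\le(2\uppi\sigma^2)^{d/2}\,\E e^{-V(G)}\le Z.
\]

When $|\xi|^2>4D$, the solver returns $0$. This adds at most $Ce^{-cD}$ to its mean
squared error, which is less than $n^{-2}$ on all the grids used, because
$D\ge\ell^4$. Assume now that $|\xi|^2\le4D$, so that $F_n\le J_n(0)\le2D$.

Use the variable $x=\sigma\psi\Sigma$. Then $J_n$ is a convex quadratic plus the
mean of the $n^2$ functions $x\mapsto\ell^2U(xe(z))$. Their gradients are
$LP$-Lipschitz, as $|e(z)|^2=P/\ell^2$. If $J_n(\psi)\le3D$, then by \eqref{eq:R}
the mean of $|xe(z)|$ on $\T_n$ is at most $4PR$. The grid integrates products of
two basis functions exactly, so
\begin{equation}\label{eq:r0}
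J_n(\psi)\le3D\quad\Longrightarrow\quad|x|\le r_0:=4\ell P^{3/2}R=\tO(R).
\end{equation}
Let $\delta=d/n^2$. Adding $\delta|x|^2/r_0^2$ to $J_n$ raises its minimum by at
most $\delta$. After rescaling the norm, Lemma~\ref{lem:vr} applies with $k=n^2$ and
$\mathcal L=LPr_0^2/(2\delta)=\tO(\kappa n^2)$. At cost $\tO(n^2\kappa^{1/2})$ it
returns $\hat\psi_n$ with
\begin{equation}\label{eq:solver}
\tfrac12\E|\hat\psi_n-\psi_n|^2\le\E J_n(\hat\psi_n)-F_n\le2d/n^2.
\end{equation}

The same accuracy is available at cost $\tO(n^2d)$. Run the centre of gravity method
on $\{|\psi|^2\le4D\}$. Its cuts use only gradients. After $t$ steps, one of its
query points has suboptimality at most $(1-1/e)^{t/D}$ times the oscillation of
$J_n$ on this ball \cite[Theorem 2.1]{Bub}. Now $J_n$ is $1$-strongly convex with
$(1+L\sigma^2)$-Lipschitz gradient. Returning the query point with the smallest
gradient therefore loses a factor of at most $1+L\sigma^2$.

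By \eqref{eq:solver} and Proposition~\ref{prop:grid}, Proposition~\ref{prop:ml}
applies with $v=\tO(d)$ and $w=\tO(\kappa^{1/2}\wedge d)$.

It remains to approximate $F(\xi)$. For a suitable $n$ with $n^2=\tO(d/\eps)$, we
have $|J_n(\hat\psi_n)-F|\le\eps$ with probability $0.99$. We evaluate
$\ell^{-2}J_n(\hat\psi_n)$ by Lemma~\ref{lem:values}, with $W=U$ and, by
\eqref{eq:r0}, $r=\tO(R)$. If $\kappa\le d^2$, part (i) costs
$\tO(d/\eps+(d\kappa/\eps)^{2/3})=\tO(d\kappa^{1/2}\eps^{-2})$. Otherwise part (ii)
with $\eta=\eps/(3D)$ costs $\tO(d^2\eps^{-2})$. \qed

\subsection{Convex potential with Lipschitz Hessian}\label{sec:H3}

Under \textbf{H3}, take $d$ finite differences of $\nabla U$ and project the
resulting matrix on the positive semidefinite cone. This gives $A\succeq0$ as close
to $\nabla^2U(0)$ as we wish, and equal to it if $\tL=0$.

\begin{lemma}\label{lem:ext}
Let $W$ be admissible and satisfy \textbf{H3}. Let $A\succeq0$ and $r>0$ satisfy
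$\|A-\nabla^2W(0)\|\le\tL r$. There is a convex $W^{\rm e}$, equal to $W$ on
$\{|x|\le r\}$, such that $x\mapsto\nabla W^{\rm e}(x)-Ax$ is $C\tL r$-Lipschitz.
A value or gradient of $W^{\rm e}$ requires one value or gradient of $W$.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth with values in $[0,1]$, equal to $1$ on $[0,2]$ and to $0$ on
$[3,\infty)$. Put $E(x)=W(x)-\ip x{Ax}/2$ and $E_1(x)=E(\chi(|x|/r)x)$. On
$\{|x|\le3r\}$ we have $\|\nabla^2E\|\le4\tL r$ and $|\nabla E|\le12\tL r^2$. Hence
$\|\nabla^2E_1\|\le C_1\tL r$ everywhere, with $C_1$ universal. Set
\[
W^{\rm e}(x)=\ip x{Ax}/2+E_1(x)+C_1\tL r(|x|-r)_+^2.
\]
On $\{|x|\le2r\}$ this is $W$ plus a convex function. Outside this ball the Hessian
of $(|x|-r)^2$ is at least $1$. So $W^{\rm e}$ is convex.
\end{proof}

To prove the second line of Theorem~\ref{thm:upper}, we may assume $\theta\le\kappa$.
Take $r=2R\log(2/\eps)$. From $U(x)/2\ge U(x/2)$ we get $\int e^{-U/2}\le2^dZ$, and
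so
\[
\pi(|x|\ge r)\le2^de^{-dr/(2R)}\le\eps.
\]
The same holds for $U^{\rm e}$, which also satisfies \eqref{eq:R}. We may therefore
integrate $e^{-U^{\rm e}}$ instead. Let $L_1=C\tL r$ be the constant of
Lemma~\ref{lem:ext}, and $\theta_1=L_1R^2/d=\tO(\theta)$. We have
$|U^{\rm e}(x)-\ip x{Ax}/2|\le L_1|x|^2/2$.

\emph{Case $\theta_1\ge1/4$.} In the variable $y=(A+L_1)^{1/2}x$, the potential
$U^{\rm e}$ is $1$-admissible. If $U^{\rm e}(x)<d$, then $|x|<R$, and thus
$|y|^2<2d(1+\theta_1)$. Section~\ref{sec:convex} applies with $\kappa$ replaced by
$2(1+\theta_1)$. The cost is $\tO(d\theta_1^{1/2}\eps^{-2})$, and here
$\theta_1^{1/2}\le8\theta_1^2$.

\emph{Case $\theta_1<1/4$.} Condition \eqref{eq:R} gives $A\succeq d/R^2$. In the
variable $y=\{(1-\theta_1)A\}^{1/2}x$ we thus have $U^{\rm e}=|y|^2/2+V(y)$, where
$V$ is $B$-admissible with $B=3\theta_1\le3/4$. We choose $\ell$ from
Theorem~\ref{thm:PS} with the constant $2$ in place of $B$.

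The second terms of $J$ and $J_n$ are $B$-admissible functions of $\psi$. Hence
$|\nabla F(\xi)|\le B|\xi|$, and gradient descent with unit step, started at $\xi$,
is within $B^{t+1}|\xi|$ of $\psi_n$ after $t$ steps. By
Proposition~\ref{prop:grid}, Proposition~\ref{prop:ml} applies with $v=\tO(B^2d)$
and $w=\tO(1)$. To approximate $F(\xi)$, use a grid with $n^2=\tO(1+Bd/\eps)$ and
Lemma~\ref{lem:values}(i). Since $Bd/\eps\le d+B^2d\eps^{-2}$, the total cost is
$\tO(d+d\theta_1^2\eps^{-2})$, and here $\theta_1^2\le\theta_1^{1/2}$. \qed

\subsection{Strongly convex potential with Lipschitz Hessian}\label{sec:third}

We now prove the third line. Rescale so that $m=2$. Then $R=\sqrt d$, $\kappa=L$
and $\theta=\tL\sqrt d$, and we may assume $1\le\theta\le d^3$. The function
$V=U-|\cdot|^2/2$ is $1$-strongly convex, and $Z=(2\uppi)^{d/2}\E e^{-V(G)}$. Write
$H=\nabla^2V$ and compute $A\succeq0$ with $\|A-H(0)\|\le1$. For a convex $W$, let
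\[
b_W(x)=\ip x{\nabla W(x)}-W(x).
\]

By \textbf{H3} alone, $H$ could exceed $H(0)$ by $\theta$ at distance $\sqrt d$.
Convexity gives a better bound at points from which one can move outwards without
making $b_V$ large.

\begin{lemma}\label{lem:inside}
For $x\in\R^d$ and $\eta\in(0,1]$,
\[
H((1-\eta)x)\preceq\eta^{-1}\mathcal H(x),\qquad
H(x)\preceq2\theta^{1/6}\mathcal H(x),
\]
where $\mathcal H(x)=H(0)+\theta^{2/3}\{1+2b_V(x)/d\}$.
\end{lemma}

\begin{proof}
Let $\hat V\ge0$ be $V$ minus its tangent plane at $x$, and let $y=(1-\eta)x$. By
convexity, $\hat V(y\pm\eta u)\le\eta\hat V(\pm u)$. Therefore
\[
V(y+\eta u)+V(y-\eta u)-2V(y)\le\eta\{V(u)+V(-u)+2b_V(x)\}.
\]
Taylor's formula on both sides gives
$\eta\ip u{H(y)u}\le\ip u{H(0)u}+\tL|u|^3+2b_V(x)$. Choosing $|u|^3=d/\tL$ proves
the first bound. For the second, take $\eta=\theta^{-1/6}$ and use
$H(x)\preceq H(y)+\tL\eta|x|$, together with
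$|x|\le\sqrt{2b_V(x)}\le\sqrt d\,\{1+b_V(x)/d\}$.
\end{proof}

The next operation removes the region where $b_W$ is large. Define
\[
W^\flat(y)=\min_{s\ge1}\{sW(y/s)+2d(s-1)\}.
\]

\begin{lemma}\label{lem:flat}
Let $W$ be admissible, $1$-strongly convex and of class $C^2$.
\begin{enumerate}
\item[(i)] $W^\flat$ is convex and $0\le W^\flat\le W$. Its gradient at $y$ is
$\nabla W(y/s)$, where $s$ is the smallest number in $[1,\infty)$ with
$b_W(y/s)\le2d$.
\item[(ii)] If $\nabla^2W\preceq\mathcal M$ on $\{b_W\le2d\}$ for a fixed matrix
$\mathcal M$, then $W^\flat(y)-\ip y{\mathcal My}/2$ is concave.
\item[(iii)] $\E e^{-W^\flat(G)}\le7\,\E e^{-W(G)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The minimized expression is jointly convex in $(y,s)$. Its derivative in $s$ is
$2d-b_W(y/s)$, and $b_W$ increases along rays. This identifies the optimal $s$. For
this $s$, the function $y'\mapsto sW(y'/s)+2d(s-1)$ touches $W^\flat$ from above at
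$y$, which gives (i). Its Hessian at $y$ is at most $\mathcal M$. The upper
symmetric second derivatives of $W^\flat$ are thus bounded by $\mathcal M$
everywhere, which gives (ii).

For (iii), put $s_j=1+j/(2d)$ and take $j=\lceil2d(s-1)\rceil$. Then
$W^\flat(y)\ge W(y/s_j)+j-1$ and $|y|\ge|y/s_j|$. The ratio of the two expectations
is therefore at most $\sum_{j\ge0}e^{1-j}s_j^d\le\sum_{j\ge0}e^{1-j/2}<7$.
\end{proof}

Write $k=n^2$. We construct a solver of cost $\tO(k\theta^{1/3})$ with
\begin{equation}\label{eq:goal}
\E|\hat\psi_n-\psi_n|^2=\tO(d/k),
\end{equation}
where the expectation includes $\xi$. As before, the solver returns $0$ unless
$|\xi|^2\le4D$. On that event, all fields with $|\psi|\le|\xi|$ are bounded by
$3\sqrt D$, because $|f|^2\le2$ (see \eqref{eq:K}).

For $s\in(0,1]$, the inequality $V(sy)\le sV(y)$ and Taylor's formula give
\[
\ip y{H(0)y}\le2V(y)/s+\tL s|y|^3/3.
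\]
Take $s=\theta^{-1/2}$ and sum over $y=\psi_nf(z)$, $z\in\T_n$. In the variable
$x=\psi\Sigma$, this shows that $\tr(x^{\mathsf T}Ax)=\tO(d\theta^{1/2})$ at
$\psi_n$. So the penalty
\[
\mathcal N(x)=\tr(x^{\mathsf T}Ax)/(2k\theta^{1/2})
\]
is $\tO(d/k)$ at $\psi_n$. We apply Lemma~\ref{lem:vr} with
$q=|\psi-\xi|^2/2+\mathcal N$, the squared norm $|x|^2+2\mathcal N(x)$, and
$\delta=d/k$. A potential whose Hessian is at most $\gamma_1A+\gamma_2$ gives
\begin{equation}\label{eq:cond}
\mathcal L=\tO(\gamma_1k\theta^{1/2}+\gamma_2).
\end{equation}
The cost is $\tO(k\theta^{1/3})$ as soon as $\mathcal L=\tO(k\theta^{2/3})$.

\emph{Fine grids, $k\ge\theta^{1/3}$.} Use the potential $V^{\rm e}$ with
$r=3\sqrt D$. This changes neither $\psi_n$ nor $F_n$, since both minimizers lie in
$\{|\psi|\le|\xi|\}$. Here $\gamma_1=1$ and $\gamma_2=\tO(\theta)$, so
$\mathcal L=\tO(k\theta^{2/3})$. The output satisfies
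$\E J_n^{V^{\rm e}}(\hat\psi_n)-F_n=\tO(d/k)$, which implies \eqref{eq:goal}.

\emph{Coarse grids, $k<\theta^{1/3}$.} Let $I=\lceil\log_2L\rceil$ and
$a=1+1/(kI)$. Let $w_0,\dots,w_I$ be probability weights proportional to $2^{-i}$.
Set
\[
W(y)=\sum_{i=0}^Iw_iV(a^iy).
\]
Then $V\le W\le V(e^{1/k}\,\cdot)$ and $b_W(y)=\sum_iw_ib_V(a^iy)$.

We bound $\nabla^2W$ in two ways. For $i<I$, the first bound of
Lemma~\ref{lem:inside} gives $w_iH(a^iy)\preceq4kIw_{i+1}\mathcal H(a^{i+1}y)$, while
the last term satisfies $w_IH\preceq1$. Alternatively, the second bound of the lemma
applies to every term. Hence
\[
\nabla^2W\preceq\tO(k\wedge\theta^{1/6})\,(A+\theta^{2/3})\quad\text{on }\{b_W\le2d\}.
\]
By Lemma~\ref{lem:flat}(ii), the same bound holds for $W^\flat$ everywhere. For this
potential, \eqref{eq:cond} gives
$\mathcal L=\tO(\theta^{1/6}k\theta^{1/2}+k\theta^{2/3})=\tO(k\theta^{2/3})$. The
point $y/s$ of Lemma~\ref{lem:flat}(i) lies on a known ray, within $2\sqrt d$ of the
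origin. Bisection thus gives $\nabla W^\flat(y)$ to the required precision with
$\tO(1)$ queries.

Let $\hat\psi_n$ be the output for $J_n^{W^\flat}+\mathcal N$. Comparison with the
point $e^{-1/k}\psi_n$ shows that, given $\xi$,
\[
\E J_n^{W^\flat}(\hat\psi_n)\le F_n+\tO(d/k).
\]
Now $V^\flat\le W^\flat$ and $V^\flat\le V$. So $\hat\psi_n$ (in expectation) and
$\psi_n$ both minimize the $1$-strongly convex function $J_n^{V^\flat}$ within
$F_n-F_n^{V^\flat}+\tO(d/k)$. The difference $F_n-F_n^{V^\flat}$ is nonnegative, and
$V^\flat$ is $L$-admissible. By Proposition~\ref{prop:grid}, Theorem~\ref{thm:PS}
and Lemma~\ref{lem:flat}(iii),
\[
\E\big[F_n-F_n^{V^\flat}\big]\le\ell^2(\log7+2\eps)+\tO(d/k).
\]
Since $k\le d$, this proves \eqref{eq:goal}.

Proposition~\ref{prop:ml} now applies with $v=\tO(d)$ and $w=\tO(\theta^{1/3})$.
Finally, $F(\xi)$ is approximated by $J_n^{V^{\rm e}}(\hat\psi_n)$ on a grid with
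$d\le k=\tO(d/\eps)$, which is a fine grid. This completes the proof of
Theorem~\ref{thm:upper}. \qed

\section{Lower bounds}\label{sec:lower}

Assume $d\ge C$ and $e^{-cd}\le\eps\le c$. We use two families of potentials,
constructed in Sections~\ref{sec:goe} and~\ref{sec:facets}. The first hides the
trace of a large random matrix. It draws on lower bounds for trace estimation
\cite{WWZ} and on the use of squared kernels in lower bounds for quadrature
\cite{Vyb}.

\begin{proposition}\label{prop:goe}
On the potentials with $1\preceq\nabla^2U\preceq2$ that satisfy \textbf{H3}, the cost
is at least $cd$, and at least $c\min\{d,\tL^2d^2\}\eps^{-2}\log^{-8}(d/\eps)$.
\end{proposition}

The second hides a common displacement of the facets of a smoothed random polytope.
Random polytopes also give the lower bound for rounding in \cite{LPST}.

\begin{proposition}\label{prop:facets}
Let $1\le\beta\le d$. Let $\varphi\ge0$ be smooth, even and convex, with
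$\varphi(0)=0$ and $\varphi\le d$ on $\{|x|\le2\sqrt d\}$. Consider the potentials
$|\cdot|^2/2+\varphi+V$, where $V$ is smooth and $\beta^2$-admissible and has a
$\beta^3$-Lipschitz Hessian. On this class the cost is at least
$c\,d\beta\eps^{-2}\log^{-17}(d/\eps)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
(a) Rescale to $m=1$, so that $\kappa=2L$ and $\theta=\tL\sqrt{8d}$. If $\tL\le1$,
Proposition~\ref{prop:goe} gives the claim. Otherwise use
Proposition~\ref{prop:facets} with $\varphi=0$ and
$\beta=\min\{\sqrt{L-1},\tL^{1/3},d\}$.

(b) Rescale to $R=8\sqrt d$, so that $\kappa=64L$ and $\theta=512\tL\sqrt d$. Let
$\varphi_0$ be the convolution of $(u-1)_+$ with a smooth even density on
$[-1/2,1/2]$. Put $\varphi(x)=\rho_2\varphi_0(\rho_1|x|/\rho_2)$. Then
$\rho_1|x|-\rho_2\le\varphi(x)\le\rho_1|x|$. The hypotheses give
$\|\nabla^2\varphi\|\le L/2$ and $\|\nabla^3\varphi\|\le\tL/2$. On
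$\{|x|\le2\sqrt d\}$, we have $\varphi=0$ if $\rho_2\ge d$, and $\varphi\le d/2$
otherwise. Apply Proposition~\ref{prop:facets} with
$\beta=\min\{\sqrt{L/2-1},(\tL/2)^{1/3},d\}\ge1$.
\end{proof}

\section{Gaussian integrals as expected convex minima}\label{sec:PS}

This section proves Theorem~\ref{thm:PS}. We write $\varrho$ for any quantity of
norm at most $d(B\ell)^C\exp(-c\ell/\sqrt{\log B})$.

Let $g(z)=e^{-\uppi|z|^2}$ on $\R^2$, and let $K_\infty$ be its $\ell$-periodization.
By Poisson summation, $K(z-u)=\ip{f(z)}{f(u)}$ is a truncation of the Fourier series
of $K_\infty(z-u)$. Consequently,
\begin{equation}\label{eq:K}
\|K-K_\infty\|_{C^1(\T)}+\|K-g\|_{C^1([-\ell/2,\ell/2]^2)}\le Ce^{-\ell},
\qquad K(0)\le2,
\end{equation}
and the derivatives of $f$ of order at most two are bounded by $C$.

Define $\mathsf E:\R^{d\times P}\to L^2(\T;\R^d)$ by $\mathsf E\psi=\psi f$. Then
$\mathsf K=\mathsf E\mathsf E^*$ is convolution with $K$. Let $\mathsf K_j$ be
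convolution with $\partial_jK$. For a continuous matrix field $H$ on $\T$ with
$0\preceq H\preceq B$, put
\[
\Gamma=\mathsf E(I+\mathsf E^*H\mathsf E)^{-1}\mathsf E^*,\qquad
\mathsf M=(I+\mathsf KH)^{-1}=I-\Gamma H.
\]
We have $\Gamma=\mathsf M\mathsf K=\mathsf K\mathsf M^*=\mathsf K-\mathsf KH\Gamma$,
and the kernel of $\Gamma$ satisfies $\|\Gamma(z,u)\|\le K(0)\le2$.

\begin{lemma}\label{lem:comm}
For $|z|\le\ell/8$ and $j=1,2$,
\[
(\mathsf M\mathsf K_j\mathsf M^*)(z,0)=-2\uppi z_j\Gamma(z,0)+\varrho.
\]
\end{lemma}

\begin{proof}
We first show, by the method of Combes and Thomas \cite{CT}, that
\begin{equation}\label{eq:decay}
\Gamma(z,u)=\varrho\quad\text{if }\operatorname{dist}_\T(z,u)\ge\ell/8.
\end{equation}
Extend $H$ periodically, and fix a unit vector $\mathbf n\in\R^2$. For
$\alpha\in\mathbb C$, let $\mathsf G_\alpha$ be convolution on the plane with
$e^{\alpha\ip{\mathbf n}z}g(z)$. For real $\alpha$, its symbol is
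\[
\exp\{\alpha^2/(4\uppi)-i\alpha\ip{\mathbf n}p-\uppi|p|^2\}.
\]
An imaginary part of $\alpha$ only translates the symbol. The real part of the
displayed function is negative only if $|p|\ge\uppi/(2|\alpha|)$. It is therefore at
least $-1/(2B)$ when $|\operatorname{Re}\alpha|\le\alpha_0:=(\log4B)^{-1/2}$. In
this strip, $I+H^{1/2}\mathsf G_\alpha H^{1/2}$ has an inverse of norm at most $2$.
So the kernel of
\[
\Gamma_\alpha=\mathsf G_\alpha-\mathsf G_\alpha H^{1/2}
(I+H^{1/2}\mathsf G_\alpha H^{1/2})^{-1}H^{1/2}\mathsf G_\alpha
\]
is analytic in $\alpha$ and bounded by $CB$. For imaginary $\alpha$, unitary
conjugation gives $\Gamma_\alpha(z,u)=e^{\alpha\ip{\mathbf n}{z-u}}\Gamma_0(z,u)$.
This identity extends to the strip, so $\|\Gamma_0(z,u)\|\le CBe^{-\alpha_0|z-u|}$.
In particular, $(I-\Gamma_0H)(I+\mathsf G_0H)=I$ also holds on bounded functions.

On periodic functions, $\mathsf G_0$ is the convolution $\mathsf K_\infty$ with
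$K_\infty$ on $\T$. Thus
\[
(I+\mathsf G_0H)\Gamma(\cdot,u)=h:=K(\cdot-u)I+(\mathsf K_\infty-\mathsf K)H\Gamma(\cdot,u).
\]
By \eqref{eq:K}, $\|h(v)\|\le Ce^{-\operatorname{dist}_\T(v,u)}+\varrho$. Writing
$\Gamma(\cdot,u)=h-\Gamma_0Hh$ and splitting the integral at distance $\ell/16$ from
$z$ proves \eqref{eq:decay}.

Now let $\chi(u)=u_j$ on $[-\ell/2,\ell/2)^2$. Since $\chi$ commutes with $H$,
\[
\chi\Gamma-\Gamma\chi=\mathsf M(\chi\mathsf K-\mathsf K\chi)\mathsf M^*.
\]
We must therefore bound $(\mathsf M\mathsf D\mathsf M^*)(z,0)$, where $\mathsf D$ has
kernel $\partial_jK(u-v)+2\uppi(u_j-v_j)K(u-v)$. This kernel is bounded by $C\ell$.
It is $\varrho$ when $|u|,|v|\le\ell/4$, by \eqref{eq:K} and
$\partial_jg(z)=-2\uppi z_jg(z)$. For $|z|\le\ell/8$, the matrix measure
$\mathsf M(z,du)=\delta_z(du)-\Gamma(z,u)H(u)\,du$ has total variation at most
$1+2B\ell^2$. By \eqref{eq:decay}, its variation on $\{|u|>\ell/4\}$ is $\varrho$.
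The claim follows.
\end{proof}

\begin{lemma}\label{lem:stein}
Let $W\ge0$ be smooth, with $0\preceq\nabla^2W\preceq b\le B$ and $W(0)\le Bd$. Let
$X=\psi_\infty^W(\xi)f$. Then
\[
\E\big[|\nabla W(X(0))|^2+\ip{X(0)}{\nabla W(X(0))}-\Delta W(X(0))\big]=b\varrho.
\]
\end{lemma}

\begin{proof}
Write $Y=\nabla W(X)$ and $H=\nabla^2W(X)$, and set
\[
S(z)=\E\ip{Y(z)}{Y(0)},\qquad T(z)=\E\tr\{H(z)\Gamma(z,0)H(0)\}.
\]
Translations of $\T$ act orthogonally on $\R^{d\times P}$, and the minimizer is
equivariant. So $X$ is stationary. From $|\nabla W|^2\le2bW$ and $F\le J(0)$ we get
$|S|\le S(0)\le b(D+2Bd)$. Also $|T|\le2db^2$.

The optimality condition reads $X=\mathsf E\xi-\mathsf KY$, so the Jacobian of
$\xi\mapsto X$ is $\mathsf M\mathsf E$. Gaussian integration by parts gives
$\E\ip{\xi f(0)}{Y(0)}=\E\tr\{H(0)\Gamma(0,0)\}$. Using
$\Gamma=\mathsf K-\mathsf KH\Gamma$, we obtain
\begin{equation}\label{eq:ibp}
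\E\ip{X(0)}{Y(0)}=K(0)\,\E\tr H(0)-\int_\T K(S+T).
\end{equation}

Let $\mathsf B_j$ be the antisymmetric generator of translations in direction $j$,
so that $\mathsf E\mathsf B_j\mathsf E^*=\mathsf K_j$. For Lipschitz functions $p,q$
of $\xi$,
\[
\E[q\ip{\nabla p}{\mathsf B_j\xi}]=\E\ip{\nabla p}{\mathsf B_j\nabla q}.
\]
Indeed, for smooth $p$ the Hessian term in the integration by parts vanishes by
antisymmetry, and the general case follows by mollification. Equivariance gives
$\partial_jY_i(z)=\ip{\nabla_\xi Y_i(z)}{\mathsf B_j\xi}$. Take $p=Y_i(z)$ and
$q=Y_i(0)$, and sum over $i$:
\[
\partial_jS(z)=\E\tr\{H(z)(\mathsf M\mathsf K_j\mathsf M^*)(z,0)H(0)\}.
\]
Thus $|\nabla S|\le bd(B\ell)^C$. By Lemma~\ref{lem:comm},
$\nabla S(z)=-2\uppi zT(z)+b\varrho$ for $|z|\le\ell/8$. Integration by parts along
the rays of $\R^2$, followed by \eqref{eq:K}, gives
\[
S(0)=\int_{\R^2}g(z)\Big\{S(z)-\frac{\ip z{\nabla S(z)}}{2\uppi|z|^2}\Big\}dz
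=\int_\T K(S+T)+b\varrho.
\]
Add this to \eqref{eq:ibp} and use $|K(0)-1|\le Ce^{-\ell}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:PS}]
For $s\in[0,1]$, let
\[
W_s(x)=-\log\E\exp\{-V(\sqrt s\,x+\sqrt{1-s}\,G)\}.
\]
This function is smooth for $s<1$, and convex by Pr\'ekopa's theorem. Since mixtures
of log-convex functions are log-convex, $W_s-sB|\cdot|^2/2$ is concave. By Jensen's
inequality, $0\le W_s(x)\le B(|x|^2+d)/2$. The heat equation gives
\[
\partial_sW_s=\{|\nabla W_s|^2+\ip x{\nabla W_s}-\Delta W_s\}/(2s).
\]
Let $\phi(s)=\ell^{-2}\E F^{W_s}(\xi)$. The minimizers are unique and grow at most
linearly in $\xi$, uniformly in $s$. So $\phi$ is continuous on $[0,1]$. On $(0,1)$,
the envelope theorem and stationarity give $\phi'(s)=\E\,\partial_sW_s(X(0))$. This is
$\varrho$ by Lemma~\ref{lem:stein} with $b=sB$. Finally,
$\phi(0)=-\log\E e^{-V(G)}$ and $\phi(1)=\ell^{-2}\E F$, and $|\varrho|\le\eps$ for
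the stated $\ell$.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Proofs for Section~\ref{sec:upper}}\label{sec:tools}

\begin{proof}[Proof of Proposition~\ref{prop:grid}]
Let $Q$ be a product of two Jackson kernels. It is an even probability density on
$\T$ and a trigonometric polynomial of degree at most $n/2$ in each variable. Its
Fourier multipliers are $1-O(|\mathbf k|^2/n^2)$. Convolution with $Q$ acts on $\psi$
as a contraction $\mathsf Q$ with $\|\mathsf Q-I\|\le\eta:=C\ell^4/n^2$.

The grid integrates trigonometric polynomials of degree less than $n$ exactly. For
$X=\psi f$ we therefore have
\[
(Q*X)(z)=\frac{\ell^2}{n^2}\sum_{u\in\T_n}Q(z-u)X(u),\qquad
\frac{\ell^2}{n^2}\sum_{u\in\T_n}Q(z-u)=1.
\]
Apply Jensen's inequality to this sum, and to the integral defining $Q*X$:
\[
\int_\T V(Q*X)\le\frac{\ell^2}{n^2}\sum_{\T_n}V(X),\qquad
\frac{\ell^2}{n^2}\sum_{\T_n}V(Q*X)\le\int_\T V(X).
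\]
If $|\psi|\le|\xi|$, replacing $\psi$ by $\mathsf Q\psi$ changes the quadratic term
by at most $2\eta|\xi|^2$. Hence
\[
J(\mathsf Q\psi_n)\le F_n+2\eta|\xi|^2,\qquad
J_n(\mathsf Q\psi_\infty)\le F+2\eta|\xi|^2.
\]
It follows that $|F_n-F|\le2\eta|\xi|^2$. By strong convexity,
$|\mathsf Q\psi_n-\psi_\infty|^2\le8\eta|\xi|^2$. Together with
$|\mathsf Q\psi_n-\psi_n|^2\le2\eta|\xi|^2$, this settles the case $B\ge1$.

For $B\le1$, the function $z\mapsto V(\psi f(z))$ has a $CB|\psi|^2$-Lipschitz
gradient. The midpoint rule gives $|J_n-J|\le C\ell^4B|\psi|^2/n^2$. Similarly,
$z\mapsto\nabla V(\psi f(z))f(z)^{\mathsf T}$ is $CB|\psi|$-Lipschitz, so
$|\nabla J_n-\nabla J|\le C\ell^3B|\psi|/n$. Conclude with
$|\psi_n-\psi_\infty|\le|\nabla J_n(\psi_\infty)|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ml}]
Draw an independent copy $\xi'$ of $\xi$ and a uniform $t\in[0,\uppi/2]$. Put
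$\zeta=\xi\cos t+\xi'\sin t$ and $\zeta'=-\xi\sin t+\xi'\cos t$. Integration along
the arc gives
\[
\E F-F(\xi)=\tfrac\uppi2\,\E[\ip{\nabla F(\zeta)}{\zeta'}\mid\xi].
\]
For each $j$, average $4^{M-j}$ copies of
$\frac\uppi2\ip{g_j(\zeta)-g_{j-1}(\zeta)}{\zeta'}$, all independent given $\xi$.
Let $\hat\Delta$ be the sum of these $M$ averages.

Without conditioning, $\zeta$ and $\zeta'$ are independent standard Gaussians. So a
copy at level $j$ has second moment
$\frac{\uppi^2}4\E|g_j(\zeta)-g_{j-1}(\zeta)|^2\le C4^{-j}v$. The expected
conditional variance of $\hat\Delta$ is thus at most $CM4^{-M}v$. Its conditional
bias is $\frac\uppi2\E[\ip{g_M(\zeta)-\nabla F(\zeta)}{\zeta'}\mid\xi]$, whose second
moment is at most $C4^{-M}v$ for the same reason.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:vr}]
Write $h=k^{-1}\sum_ih_i$. Let $x^\star$ be the minimizer and $\Delta(\cdot)$ the
suboptimality. Put $a=\min\{1/2,\sqrt{k/\mathcal L}\}$ and $\iota=\sqrt\delta/5$.
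Given an anchor $\bar x$ and a state $z$, draw $i$ uniformly and set
\begin{gather*}
y=(1-a)\bar x+az,\qquad p=\nabla h_i(y)-\nabla h_i(\bar x)+\nabla h(\bar x),\\
z^+=\operatorname*{argmin}_u\{\ip{\hat p}u+q(u)+\tfrac32\mathcal La|u-z|^2\},\qquad
x^+=(1-a)\bar x+az^+,
\end{gather*}
where $\hat p$ is the computed value of $p$, so that $|\hat p-p|\le3\iota$. Strong
convexity of this subproblem and Young's inequality give
\[
\ip p{z^+-x^\star}+q(z^+)-q(x^\star)\le
\tfrac32\mathcal La\{|z-x^\star|^2-|z^+-x^\star|^2-|z^+-z|^2\}+5\iota^2.
\]
Smoothness gives
\[
h(x^+)\le h(y)+a\ip p{z^+-z}+\tfrac32\mathcal La^2|z^+-z|^2
+|p-\nabla h(y)|^2/(4\mathcal L).
\]
Let $\mathcal D=h(\bar x)-h(y)-\ip{\nabla h(y)}{\bar x-y}$. Cocoercivity of the
$\nabla h_i$ gives $\E|p-\nabla h(y)|^2\le2\mathcal L\mathcal D$. Convexity gives
\[
h(y)+a\ip{\nabla h(y)}{x^\star-z}\le(1-a)\{h(\bar x)-\mathcal D\}+ah(x^\star).
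\]
Combine these inequalities with $q(x^+)\le(1-a)q(\bar x)+aq(z^+)$:
\[
\E\Delta(x^+)\le(1-a)\Delta(\bar x)
+\tfrac32\mathcal La^2\{|z-x^\star|^2-\E|z^+-x^\star|^2\}+5a\iota^2.
\]
Start from $z=\bar x=x_0$. After every $k$ steps, replace the anchor by the mean of
the last $k$ points $x^+$. Sum over $S=\lceil8/a\rceil$ such blocks, and use
$|x_0-x^\star|^2\le2\Delta(x_0)$. The mean of the $S$ new anchors then has expected
suboptimality at most $4\Delta(x_0)/(aS)+5\iota^2\le\Delta(x_0)/2+5\iota^2$. This
takes $O(k/a)$ evaluations. Restart $O(\log(2+\Delta_0/\delta))$ times.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:values}]
(i) Give each point of $\T_{2^i}$ a parent in $\T_{2^{i-1}}$ by rounding down. Then
$\bar w$ is the sum, over $0\le i\le\log_2n$, of the mean of the $4^i$ differences
$W(X(z))-W(X(\text{parent of }z))$. The term $i=0$ is $W(X(0))-W(0)$.

Write each difference as the integral over $[0,1]$ of a derivative along a segment.
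By Bernstein's inequality $X$ is $C\ell r$-Lipschitz, so the integrand is
$C\ell^4Lr^24^{-i}$-Lipschitz. Use stratified sampling with $\lceil N4^{-i}\rceil$
strata, independently for each difference. With $s$ strata, the variance for a
$1$-Lipschitz integrand is at most $s^{-3}$. Level $i$ therefore has variance at most
$C(\ell^4Lr^2)^2N^{-3}$ and cost at most $N+4^i$. Choose $N$ to make the total
variance $\eps^2$.

(ii) The function $h(s)=\ip y{\nabla W(sy)}$ is nondecreasing on $[0,1]$, with values
in $[0,L|y|^2]$ and integral $W(y)$. With $s_i=1-(1-\eta)^i$,
\[
W(y)\ge\sum_{i=0}^Nh(s_i)(s_{i+1}-s_i)\ge(1-\eta)\int_0^{s_N}h
\ge(1-\eta)W(y)-L|y|^2(1-\eta)^N.
\]
Apply this at each grid point.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:goe}}\label{sec:goe}

Here and in the next section we use a standard fact \cite{BGL}. If $U$ is even and
$\nabla^2U\succeq1$, then for every unit vector $u$,
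\begin{equation}\label{eq:subg}
\pi(\ip ux^2)\le1,\qquad\pi(|\ip ux|\ge t)\le2e^{-t^2/2}.
\end{equation}

Suppose that $q$ queries suffice, where $1\le q\le d\eps^{-2}$. Let $\mathbf G$ be
standard Gaussian in the space of symmetric operators on $(\R^d)^{\otimes p}$, with
the Frobenius norm. Let $\gamma$ be an independent standard Gaussian variable. Set
\[
\mathbf M=\mathbf G+\gamma I/\sqrt q,\qquad
U(x)=\tfrac34|x|^2+\delta\ip{\Phi(x)}{\mathbf M\Phi(x)},
\]
with one of the following choices.
\begin{enumerate}
\item[(1)] $p=1$, $\Phi(x)=x/\sqrt d$ and $\delta=c\sqrt d$. Here we also assume
$q\le d/4$.
\item[(2)] $p=\lceil\log16q\rceil$, $\Phi(x)=\chi(|x|/\sqrt d)(x/|x|)^{\otimes p}$
and $\delta=cp^{-4}\min\{\sqrt d,\tL d\}$. Here $\tL>0$, and $\chi$ is smooth with
values in $[0,1]$, equal to $0$ on $[0,1/20]$ and to $1$ on $[1/10,\infty)$.
\end{enumerate}

Let $\|\mathbf G\|_\vee$ be the supremum of $\mathbf G$, viewed as a $2p$-linear
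form, over unit vectors. It is at most twice the maximum over $1/(4p)$-nets, which
involves at most $(9p)^{2pd}$ centred Gaussians of variance at most one. Hence the
convex set
\[
\mathcal K=\{\|\mathbf G\|_\vee+|\gamma|\le Cp\sqrt d\}
\]
has probability at least $0.99$. On $\mathcal K$, the $j$th derivative of the second
term of $U$ is bounded by $C\delta p^{j+1}d^{(1-j)/2}$ for $j=2,3$. The third
derivative vanishes in case (1). So $U$ belongs to the class if $c$ is small.

We claim that on $\mathcal K$, every orthogonal projection $\Pi$ of rank $q$
satisfies
\begin{equation}\label{eq:mass}
\pi(|(I-\Pi)\Phi|^2)\ge1/4.
\end{equation}
In case (1), $d=\pi(\ip x{\nabla U})\le2\pi(|x|^2)$, and $\pi(|\Pi x|^2)\le q$ by
\eqref{eq:subg}. In case (2), the density $\pi$ is at most $\uppi^{-d/2}$. Thus
$\pi(|x|\le\sqrt d/10)\le(2e/100)^{d/2}$, and $\pi(|\Phi|^2)\ge1/2$. For independent
$x,x'\sim\pi$, the Cauchy--Schwarz inequality and \eqref{eq:subg} give
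\[
\pi(|\Pi\Phi|^2)^2\le q\,\E\ip{\Phi(x)}{\Phi(x')}^2\le q(Cp/d)^p\le qe^{-p}\le1/16.
\]
This proves \eqref{eq:mass}.

Fix the seed of the algorithm. A query at $x$ can be answered from the single vector
$\mathbf M\Phi(x)$. We may thus assume that the algorithm observes $\mathbf M$ on $q$
adaptively chosen orthonormal vectors. Let $\Pi$ project on their span. All observed
linear functionals of $(\mathbf G,\gamma)$ vanish on the direction
$(-\Pi/\sqrt q,1)$, which has norm $\sqrt2$. Condition on the observations and on the
component orthogonal to this direction. The coordinate $t$ along the direction is
then $N(0,1/2)$, and $\hat Z$ is fixed.

The values of $t$ corresponding to $\mathcal K$ form an interval. On it,
\eqref{eq:mass} gives
\[
\frac{d}{dt}\log Z=-\frac\delta{\sqrt q}\,\pi(|(I-\Pi)\Phi|^2)\le-\frac\delta{4\sqrt q}.
\]
Success confines $\log Z$ to an interval of length $3\eps$. Therefore
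\[
0.74\le\PP(\text{success},\mathcal K)\le12\eps\sqrt q/\delta.
\]
In case (1) this is impossible for small $\eps$, so more than $d/4$ queries are
needed. In case (2) it gives the second bound. \qed

\subsection{Proof of Proposition~\ref{prop:facets}}\label{sec:facets}

Let $N=\lceil(d/\eps)^{C_0}\rceil$ and $\nu=\log N$, with $C_0$ a large constant. The
constants in the estimates below do not depend on $C_0$. The conditions on $d$ and
$\eps$ are chosen last, so that $\nu\le d$. Set
\[
h=\frac1{10\nu},\qquad w=\frac h\beta,\qquad w_0=\frac h{2\nu},\qquad c_0=e^{-5}.
\]

\paragraph{The facets.}
Draw $a_1,\dots,a_N$ independently from $N(0,I/d)$. Let $\mathbf A_S$ be the matrix
with rows $(a_i)_{i\in S}$. Let $n(x,u)=\#\{i:|\ip{a_i}x|\ge u\}$, with mean
$\bar n(x,u)$. With positive probability, for all $S,x,u$,
\begin{equation}\label{eq:facets}
\|\mathbf A_S\|\le C(1+\sqrt{|S|\nu/d}),\qquad
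\bar n/2-Cd\nu\le n\le2\bar n+Cd\nu.
\end{equation}
The first bound follows from Gaussian concentration of the operator norm and a union
bound. The second is the relative deviation inequality of Vapnik and Chervonenkis
\cite[Theorem 5.1]{BBL}, for a class of VC dimension $O(d)$. Fix such vectors. In
particular $|a_i|\le C$.

For $u\ge1$ we have $\bar n(x,u-1/\nu)\le C\bar n(x,u)+1$. Indeed, the ratio of the
two Gaussian tails is bounded if $u\sqrt d/|x|\le2\sqrt\nu$, and otherwise the left
side is at most $1$. Also $\bar n(x,c_0\sqrt\nu)\ge N^{1/3}$ when $|x|\ge c_0\sqrt d$.
Hence
\begin{align}
n(x,u-1/\nu)&\le C\{n(x,u)+d\nu\}&&\text{for }u\ge1,\label{eq:double}\\
n(x,c_0\sqrt\nu)&>d&&\text{for }|x|\ge c_0\sqrt d.\label{eq:many}
\end{align}

\paragraph{The potentials.}
For $y\in\R^N$, let
\[
\Psi(y)=\max\Big\{\ip py-\frac w{2\beta}|p|^2:\ p\ge0,\ \sum_ip_i\le d\Big\}.
\]
This function is convex and nondecreasing in each variable, with
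$(\beta/w)$-Lipschitz gradient. The maximizer is $p_i=(\beta/w)(y_i-t(y))_+$, where
$t(y)$ is the least nonnegative number for which $\sum_ip_i\le d$. The map $t$ is
$1$-Lipschitz for $|\cdot|_\infty$. At most $d/\beta$ coordinates of $y$ exceed
$t(y)+w$.

Let $\bar\Psi(y)=\E\Psi(y+w\zeta)$, where the $\zeta_i$ are independent, with a fixed
smooth density supported in $[-1,1]$ and of finite Fisher information. One integration
by parts gives $\|\nabla^3\bar\Psi\|\le C\beta/w^2$. Near $y$, the function
$\bar\Psi$ depends only on the coordinates in
\[
\mathcal I(y)=\{i:y_i\ge t(y)-3w\}.
\]
For $\omega\in\R^N$, put
\[
y_i(x)=|\ip{a_i}x|-2-\omega_i,\qquad V_\omega(x)=\varsigma\,\bar\Psi(y(x)),\qquad
\varsigma=c\nu^{-5}.
\]

Suppose that $|\omega|_\infty\le h$. Then $V_\omega$ is even, convex and nonnegative,
and it vanishes at $0$. Let $t_0(x)$ be the value of $t(y(x))$ for $\omega=0$. Then
$|t(y(x))-t_0(x)|\le h$, so
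\[
\mathcal I(y(x))\subset S(x):=\{i:|\ip{a_i}x|\ge2+t_0(x)-5h\}.
\]
In particular, the absolute values cause no singularity. We have
$n(x,2+t_0+2h)\le d$, so \eqref{eq:double} gives $|S(x)|\le Cd\nu$, and
\eqref{eq:facets} gives $\|\mathbf A_{S(x)}\|\le C\nu$. Therefore
\[
\|\nabla^2V_\omega\|\le C\varsigma\nu^2\beta/w\le\beta^2,\qquad
\|\nabla^3V_\omega\|\le C\varsigma\nu^3\beta/w^2\le\beta^3.
\]
So $U_\omega=|\cdot|^2/2+\varphi+V_\omega$ belongs to the class. Denote its
normalizing constant by $Z_\omega$ and its density by $\pi_\omega$.

\paragraph{Sensitivity of $Z_\omega$.}
We have $V_\omega(x)\le\varsigma d\max_i|\ip{a_i}x|$. Thus $\varphi+V_\omega\le2d$ on
a set of standard Gaussian measure at least $1/2$. It follows that $\pi_\omega$ is at
most $2e^{2d}$ times the Gaussian density, and
\begin{equation}\label{eq:small}
\pi_\omega(|x|\le c_0\sqrt d)\le2e^{2d}(c_0\sqrt e)^d\le e^{-d}.
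\end{equation}
For $|x|\ge c_0\sqrt d$, \eqref{eq:many} gives $t(y(x))\ge c_0\sqrt\nu/2\ge1$. At such
points $\sum_i\partial_i\bar\Psi=d$, and $\partial_i\bar\Psi=0$ unless
$|\ip{a_i}x|\ge c_0\sqrt\nu/2$. The derivatives
\[
\partial_{\omega_i}\log Z_\omega=\varsigma\,\pi_\omega(\partial_i\bar\Psi(y(x)))
\]
are nonnegative and sum to at most $d$. By \eqref{eq:subg} and \eqref{eq:small}, each
is at most $3dN^{-c}$. Hence, on $\{|\omega|_\infty\le h\}$,
\begin{equation}\label{eq:lip}
|\nabla_\omega\log Z_\omega|^2\le3d^2N^{-c}.
\end{equation}

\paragraph{Two priors.}
Under $\PP_\lambda$, let $\omega_i=w_0\log E_i$, where the $E_i$ are independent
exponential variables of rate $\lambda$. We compare $\lambda=1$ with
$\lambda=1+\alpha$, where $\varsigma dw_0\log(1+\alpha)=10\eps$. Then
$\alpha\le C\eps\nu^7/d\le1$. Under both priors, the event
\[
\mathcal G=\{N^{-2}\le E_i\le2\nu\text{ for all }i\}
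\]
has probability at least $1-3/N$, and it implies $|\omega|_\infty\le h$.

The law of $\log E_i$ is a translate of a fixed log-concave law. So the law of
$\omega$ satisfies a Poincar\'e inequality with a universal constant \cite{BGL}. Apply
it to $\log Z$ composed with the projection on $[-h,h]^N$, and use \eqref{eq:lip}.
For large $C_0$ there are numbers $z_\lambda$ such that, with
$\PP_\lambda$-probability $0.99$, the event $\mathcal G$ holds and
$|\log Z_\omega-z_\lambda|\le\eps$.

Couple the priors by $\omega_i'=\omega_i-w_0\log(1+\alpha)$. When both vectors lie in
$[-h,h]^N$, we have $V_{\omega'}\ge V_\omega$ everywhere, and
$V_{\omega'}=V_\omega+10\eps$ on $\{|x|\ge c_0\sqrt d\}$. By \eqref{eq:small},
$Z_{\omega'}/Z_\omega\le e^{-10\eps}+e^{-d}\le e^{-8\eps}$. Hence
$z_1-z_{1+\alpha}\ge6\eps$. A valid estimator therefore identifies the prior with
probability at least $0.74$ under each. The two laws of its transcript must be at
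total variation distance at least $0.48$.

\paragraph{Information in the queries.}
Fix the seed of an algorithm making $q\le N$ queries. Strengthen the oracle so that,
at $x$, it reveals $t(y(x))$, the set $\mathcal I(y(x))$, and the $\omega_i$ indexed by
this set. These data determine $U_\omega$ near $x$.

The value $t(y)$ is determined by the coordinates above it. So a transcript fixes the
revealed $E_i$, and says of each of the others only that it exceeds a threshold
$e_i\ge0$. Given the transcript, the unrevealed $E_i-e_i$ are independent exponential
variables of rate $\lambda$. The likelihood of the transcript is proportional to
$\lambda^ke^{-\lambda T}$. Here $k$ is the number of revealed indices, and $T$ is the
sum of the revealed $E_i$ and the remaining thresholds.

We bound $k$. Condition on the transcript before a query $x$, and suppose that all
$e_i\le2\nu$, as is the case on $\mathcal G$. Each unrevealed $y_i(x)$ then has
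conditional density at most $(1+\lambda e_i)/w_0\le C\nu^3$. Cover
$[t_0(x)-5h,t_0(x)+5h]$ by $O(\beta)$ consecutive intervals of length $w$. Each
contains on average at most $Cd\nu^3/\beta$ of the unrevealed $y_i(x)$ with
$i\in S(x)$. By Chernoff's bound, its count exceeds six times this bound with
probability at most $e^{-\nu^3}$.

On $\mathcal G$, a newly revealed index belongs to $S(x)$. Its coordinate either lies
in $[t-3w,t+w]$, or is one of the at most $d/\beta$ coordinates above $t+w$. A union
bound over intervals and queries shows that
\[
\mathcal E=\{k\le k_0\},\qquad k_0=Cqd\nu^3/\beta,
\]
has probability at least $0.99$ under both priors.

Let $\mathcal R=(1+\alpha)^ke^{-\alpha T}$ be the likelihood ratio. Then
\[
\E_1[\mathcal R^2\mathbf 1_{\mathcal E}]
=\E_{1+2\alpha}\Big[\Big(\frac{(1+\alpha)^2}{1+2\alpha}\Big)^k\mathbf 1_{\mathcal E}\Big]
\le e^{\alpha^2k_0}.
\]
If $\alpha^2k_0\le0.1$, the total variation distance is at most
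$\frac12\{(e^{0.1}-0.98)^{1/2}+0.02\}<0.2$, a contradiction. Hence
$q\ge c\beta/(\alpha^2d\nu^3)\ge c\,d\beta\eps^{-2}\nu^{-17}$. \qed

\end{document}
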